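\documentclass[abstracton]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\DeclareMathOperator{\ord}{ord}

\title{The theta-null divisor and the birational type of hypersurfaces in $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kodaira dimension of prime divisors in the moduli space $\M_g$ of complex curves. The conormal line of such a divisor is spanned by a quadratic differential, and we use it to bound the canonical class of a desingularization from below.

On the divisor of curves with a vanishing theta-null we construct two further classes, from the Hessian of the theta function and from the branch points of the half-canonical pencil. We deduce that this divisor is of general type for $g\ge14$. We also show that every prime divisor in $\M_g$ is of general type for $g\ge43$.
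\end{abstract}

\section{Introduction}

By the work of Harris, Mumford and Eisenbud \cite{HM,EH87}, the space $\M_g$ is of general type for $g\ge24$. Farkas \cite{F26} has recently reached genus $19$, while $\M_g$ is uniruled for $g\le16$ (see \cite{FV26}). The general type results rest on special effective divisors. The birational geometry of these divisors themselves is less well understood. Their singularities are mostly unknown, so adjunction does not directly produce pluricanonical forms on them.

The most classical example is the \emph{theta-null divisor}
\[
\mathcal T_g=\{[C]\in\M_g \mid C\text{ has an even theta characteristic }\eta\text{ with }H^0(C,\eta)\ne0\}.
\]
Teixidor i Bigas \cite{T88} proved that it is irreducible and computed its class. Its lift to the moduli space of even spin curves governs the Kodaira dimension of that space \cite{F10}. Farkas and Verra \cite{FV09} showed that it is uniruled for $g\le9$. In the other direction we prove:

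\begin{theorem}\label{thm:A}
$\mathcal T_g$ is of general type for every $g\ge14$.
\end{theorem}

In genus $14$, $15$ and $16$ the ambient space is uniruled. Our argument does not decide the cases $10\le g\le13$.

For larger genus we need no special property of the divisor.

\begin{theorem}\label{thm:B}
Let $g\ge31$ and $g\ne36,40,42$. Then every prime divisor in $\M_g$ is of general type.
\end{theorem}

This covers the Brill--Noether divisors and all divisorial components of the Gieseker--Petri locus. The closest earlier results known to me concern $\mathcal A_g$. There Freitag \cite{Fr} raised the corresponding question, and Tsuyumine \cite{Ts86} and Weissauer \cite{W} answered it in large genus using holomorphic tensors. The idea of controlling a subvariety through the ambient cotangent bundle is theirs.

The strategy is as follows. Let $X$ be a smooth model of a divisor $Z\subset\M_g$, and let $h$ be the class dual to its conormal line. Away from degenerations and automorphisms, $K_X$ equals $13\lambda-\delta+h$. We estimate the difference along every prime divisor of $X$, without using any information on the singularities of $Z$. This requires a Reid--Tai inequality, as in \cite{HM}, which survives the loss of one eigenvalue. We then bound $h$ from below. A general bound gives Theorem \ref{thm:B}. For Theorem \ref{thm:A} we combine a sharper bound with an effective divisor on $\mathcal T_g$.

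\paragraph{Outline of the paper}
Section \ref{sec:moduli} contains the estimate for $K_X$ and the facts we need on divisors of small slope. Section \ref{sec:aut} treats automorphisms and ends with a criterion for general type. The two classes on $\mathcal T_g$ are constructed in section \ref{sec:div}. Both theorems are proved in section \ref{sec:app}.

\section{Divisors in the moduli space of curves}\label{sec:moduli}

We work over $\mathbb C$ and assume $g\ge14$. Divisor classes are taken on the moduli stack, with rational coefficients. The logarithmic cotangent bundle $\Omega^{\log}$ of $\Mb_g$ has fibres $H^0(C,\omega_C^2)$ and determinant $13\lambda-\delta$. We put $\kappa=12\lambda-\delta$.

\subsection{The canonical class}

Let $Z\subset\M_g$ be a prime divisor. Its general point is a curve $C$ without automorphisms, and the conormal line there is spanned by some $q\in H^0(C,\omega_C^2)$. Choose a smooth projective model $X$ of $Z$ on which $[C]\mapsto[C,\langle q\rangle]$ extends to a morphism to the coarse space of lines in $\Omega^{\log}$. Let $h$ be the pullback of the dual of the tautological line. Other pullbacks to $X$ keep their names. By the Torelli theorem, $\lambda$ is big on $X$.

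Let $\Gamma\subset X$ be a prime divisor. Take a small polydisc $U$ around a general point of $\Gamma$, with $\Gamma=\{x=0\}$, and let $C_0$ be the stable curve at its centre. On a cyclic cover $U'\to U$, given by $x=w^e$, the moduli map lifts to the deformation space of $C_0$. The lift is equivariant for an automorphism $\sigma$ of $C_0$ of order $e$.

For a node $\nu$ of $C_0$ with smoothing parameter $t_\nu$, set
\[
\ell_\nu=\ord_w(t_\nu)/e>0 .
\]
Then $\ord_\Gamma\delta_i$ is the sum of the $\ell_\nu$ over the nodes of type $i$. If $\sigma=1$, the $\ell_\nu$ are integers. If $\sigma$ is the identity on one branch at $\nu$ and has order $n$ on the other, equivariance gives
\begin{equation}\label{eq:ell}
\ell_\nu\ge1/n .
\end{equation}

Write the eigenvalues of $\sigma$ on $H^0(C_0,\omega^2)$ as $e^{2\pi ia_j}$ with $0\le a_j<1$. Here the action is normalized so that $w$ has eigenvalue $e^{2\pi i/e}$. Put
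\[
a'(\sigma)=\sum_ja_j-\max_ja_j .
\]

\begin{lemma}\label{lem:K}
We have $K_X\equiv13\lambda-\delta+h+\sum_\Gamma(r_\Gamma-1)\Gamma$ with $r_\Gamma\ge a'(\sigma)$. If $C_0$ is smooth and $\sigma=1$, then $r_\Gamma\ge1$.
\end{lemma}

\begin{proof}
On $U'$, pulling back forms gives an equivariant map
\[
\Omega^{\log}/\langle q\rangle\longrightarrow\Omega_{U'}(\log\{w=0\})
\]
between bundles of rank $3g-4$, which is generically an isomorphism. The target has an invariant basis, pulled back from $\Omega_U(\log\Gamma)$. The formula therefore holds with $er_\Gamma$ equal to the order in $w$ of the determinant.

Choose a basis of eigensections of the source. Its eigenvalues are the $e^{2\pi ia_j}$ with one omitted. A section with eigenvalue $e^{2\pi ia_j}$ maps to a form divisible by $w^{ea_j}$, so $r_\Gamma\ge a'(\sigma)$. If $C_0$ is smooth and $\sigma=1$, the map factors through $\Omega_U$, so $r_\Gamma\ge1$.
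\end{proof}

By \cite{BDPP}, a class on $X$ is pseudoeffective if it is nonnegative on all curves meeting a fixed dense open set. We use this twice.

\begin{lemma}\label{lem:h}
The class $N=h+\kappa/(g-1)$ is pseudoeffective on $X$.
\end{lemma}

\begin{proof}
After base change, a curve meeting a suitable open set carries a stable family $S\to T$ with smooth general fibre $F$. The differential $q$ defines an effective divisor of class $2\omega+hF$ on $S$. By Arakelov's theorem, $\omega=\omega_{S/T}$ is nef. Hence $2\kappa+(2g-2)h\ge0$ on $T$.
\end{proof}

\subsection{Divisors of small slope}

We recall two divisors from \cite[Theorems 1 and 2]{EH87}. Neither has a boundary component.

If $g+1$ is composite, let $D$ be a Brill--Noether divisor. It is irreducible by \cite{EH89}, and its class is a positive multiple of
\[
(g+3)\lambda-\tfrac{g+1}6\delta_0-\sum_{i\ge1}i(g-i)\delta_i .
\]
If $g+1$ is prime, write $g=2k-2$ and let $D$ be the Petri divisor for pencils of degree $k$. Its class is
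\[
\frac{2(2k-4)!}{k!\,(k-2)!}\Big((6k^2+k-6)\lambda-k(k-1)\delta_0-\sum_{i\ge1}f_i\delta_i\Big),
\]
where $f_1=(2k-3)(3k-2)$, $f_2=3(k-2)(4k-3)$, and the $f_i$ increase with $i$.

In both cases write $[D]=b\,(s\lambda-\delta_0-\sum_{i\ge1}b_i\delta_i)$. The slope $s$ is $6+\frac{12}{g+1}$ in the first case and $6+\frac{14g+4}{g(g+2)}$ in the second. For $g\ge14$ we get
\begin{equation}\label{eq:slope}
s\le34/5,\qquad b_1=12-s,\qquad b_i\ge9\quad(i\ge2).
\end{equation}

A \emph{bridge} in a stable curve is a connected subcurve of arithmetic genus $1$ or $2$ whose complement is connected and meets it in exactly two nodes $\nu_1,\nu_2$. Let $\rho_\Gamma$ be the maximum of $\min(\ell_{\nu_1},\ell_{\nu_2})$ over the bridges of $C_0$. Set $\rho_\Gamma=0$ if there are none.

\begin{lemma}\label{lem:D}
Let $m\ge0$ be the multiplicity of $Z$ in $D$, and put $\mu=m/b$. On $X$ we have
\[
s\lambda-\delta_0-\sum_{i\ge1} b_i\delta_i\equiv\mu h+G,
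\]
where $G$ is effective and $\ord_\Gamma G\ge3\rho_\Gamma$ for all $\Gamma$.
\end{lemma}

\begin{proof}
For $p=1,2$, let $o_p$ be the order of vanishing of $D$ along the unramified gluing map $\Mb_{p,2}\times\Mb_{g-p-1,2}\to\Mb_g$. The leading term of the equation of $D$ is a nonzero section of $\mathcal O(D)$ tensored with the $o_p$-th symmetric power of the conormal bundle.

Fix a general point of the second factor. In the first factor take a general pencil of plane cubics, respectively of curves of type $(2,3)$ on a quadric, with two base points marked. These curves cover the source. On them the conormal bundle is $\mathcal O(1)^{\oplus2}$, the $\delta_i$ with $i\ge1$ vanish, and $(\lambda,\delta_0)$ equals $(1,10)$, respectively $(2,18)$. Hence
\[
o_1\ge b(10-s)\ge3b,\qquad o_2\ge b(18-2s)\ge3b .
\]

Write $D=m\overline Z+D'$, and let $f$ be a local equation of $\overline Z$. Along $\overline Z$, the differential $df$ is a section of $\Omega^{\log}\otimes\mathcal O(\overline Z)$ which generically spans the conormal line. So $[\overline Z]\equiv h+J$ on $X$, where $J$ is the vanishing divisor of $df$.

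Put $G=(mJ+D'|_X)/b$. At a bridge let $I=(t_{\nu_1},t_{\nu_2})$. Orders along $I$ are additive, and $f\in I^j$ implies $df\in I^j\Omega^{\log}$. The bounds on $o_p$ now give the claim.
\end{proof}

\section{Automorphisms}\label{sec:aut}

Fix $\Gamma$. We call weights $w_\nu$ on the nodes of $C_0$ \emph{admissible} if the following hold.
\begin{enumerate}
\item At a nonseparating node, $w_\nu\ge1/2$.
\item At a separating node, $w_\nu\ge6$. If $\nu$ cuts off a tail of genus one, we only ask for $w_\nu\ge4$, unless $\sigma$ preserves the tail and acts on it with order $3$ or $6$.
\item If $\sigma=1$ and $C_0$ is singular, then $\sum w_\nu\ell_\nu\ge1$.
\end{enumerate}

\begin{lemma}\label{lem:age}
If $\sigma\ne1$ and the weights are admissible, then
\[
a'(\sigma)+\sum_\nu w_\nu\ell_\nu+3\rho_\Gamma\ge1 .
\]
\end{lemma}

\begin{proof}
Put
\[
\Lambda=\sum_j(1-\cos2\pi a_j)=3g-3-\operatorname{Re}\operatorname{tr}\big(\sigma\mid H^0(\omega^2)\big).
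\]
We have $1-\cos2\pi a\le\min(2,\,4.56\,a)$ for $a\ge0$, so $a'(\sigma)\ge(\Lambda-2)/4.56$. In particular
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
\Lambda\ge&4&9/2&6&7\\\hline
a'(\sigma)>&2/5&1/2&7/8&1
\end{array}
\end{equation}

\emph{Step 1: contributions to $\Lambda$.} Let $C_v$ be the components of the normalization, of genus $g_v$. Let $P_v\subset C_v$ be the preimage of the nodes, and put $\chi_v=2g_v-2+|P_v|$. Taking residues gives an exact sequence
\[
0\to\bigoplus_vH^0(C_v,\omega_{C_v}^2(P_v))\to H^0(C_0,\omega^2)\to\bigoplus_\nu\mathbb C\to0 ,
\]
whose last term is a permutation representation. So $\Lambda$ is a sum of nonnegative contributions from the orbits of components and of nodes.

An orbit of $r\ge2$ nodes contributes $r$. An orbit of $r\ge2$ components contributes $r(3g_v-3+|P_v|)\ge r\chi_v-r$.

Suppose that $\sigma$ preserves $C_v$ and has order $n\ge2$ on it. Let $F_v$ be the number of its fixed points, of which $f_v$ lie in $P_v$. Riemann--Hurwitz gives $F_v\le2+2g_v/(n-1)$. By the holomorphic Lefschetz formula, $C_v$ contributes
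\begin{equation}\label{eq:lef}
3g_v-3+|P_v|+\frac{f_v}2+\sum\Big(\frac12+\cos\phi\Big)\ \ge\ \chi_v-2+f_v+\Big(g_v+1-\frac{F_v}2\Big).
\end{equation}
The sum runs over the rotation angles $\phi$ at the fixed points outside $P_v$. The last bracket is nonnegative.

\emph{Step 2: a lower bound.} Consider the union of the components on which $\sigma$ is not the identity, and let $Y$ be a connected component of it. Suppose that $Y$ has arithmetic genus $p$ and meets the rest of $C_0$ in $k$ nodes, which we call attaching nodes. These are fixed, so $Y$ is invariant.

Choose a rooted spanning tree in the graph of orbits of components and nodes of $Y$. Compared with its share of $\sum\chi_v$, an invariant component has a deficit of at most $2$, and an orbit of length $r\ge2$ has a deficit of at most $r$. Except at the root, this deficit is covered by the edge leading towards the root. Indeed, a fixed node between two different orbits joins invariant components, and adds $1$ to each of their numbers $f_v$. Any other orbit of nodes between two different orbits has length at least $2$, and this length is a multiple of the lengths of both.

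Suppose first that $Y=C_0$. If there are at least two orbits of components, take a root of length at most $g-1$; then $\Lambda\ge g-1$. A single orbit of length at most $2$ gives $\Lambda\ge2g-4$. A single longer orbit leaves no node fixed, and $\Lambda=3g-3$. In all these cases \eqref{eq:table} finishes the proof.

Now let $k\ge1$, and take as root a component through an attaching node. We have $\sum_{C_v\subset Y}\chi_v=2p-2+k$, and each attaching node adds $1$ to some $f_v$. Therefore
\begin{equation}\label{eq:Lambda}
\Lambda\ge2p+2k-4 .
\end{equation}

\emph{Step 3: orders at attaching nodes.} Let $n$ be the order of $\sigma$ on a component $C_v\subset Y$ through an attaching node. If $g_v\ge1$, then $n\le4g_v+2$, by Wiman's bound when $g_v\ge2$.

If $g_v=0$, we claim that $n\le2p$. The set $P_v$ contains a free orbit of $n$ points. A self-node of $C_v$ uses two points and adds $1$ to $p$. A connected component $W$ of the rest of $Y$ which meets $C_v$ in $j$ points adds $p_a(W)+j-1$. This is at least $j/2$ unless $j=1$ and $p_a(W)=0$. If such a $W$ met the free orbit, it would be moved by $\sigma$. It would then contain no attaching node, contradicting stability. This proves the claim.

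We draw three conclusions.
\begin{itemize}
\item[(a)] We always have $p\ge1$ and $n\le4p+2$.
\item[(b)] If $p\le3$ and some $n\ge7$, then $g_v\in\{2,3\}$ and $F_v\le g_v$. By \eqref{eq:lef}, the bound \eqref{eq:Lambda} improves by $2$.
\item[(c)] If $p=1$ and some $n\ge3$, then $Y=C_v$ is a smooth elliptic curve. Otherwise $Y$ would have a rational leaf with three fixed points.
\end{itemize}

\emph{Step 4: the remaining cases.} By \eqref{eq:table} and \eqref{eq:Lambda} we may assume $p+k\le5$. Let $\Sigma=\sum w_\nu\ell_\nu+3\rho_\Gamma$, and apply \eqref{eq:ell} at the attaching nodes.

Let $p+k=5$, so that $a'>7/8$. If $k=1$, then $\Sigma\ge6/18$. If $k\ge2$, either all $n\le6$ and $\Sigma\ge1/6$, or $\Lambda\ge8$ by (b).

Let $k=1$ and $p\le3$. If $n\le6$, admissibility gives $\Sigma\ge1$. Otherwise (b) gives $a'+\Sigma>2/5+6/10$ for $p=2$, and $a'+\Sigma>7/8+6/14$ for $p=3$.

Let $k=2$ and $p\le2$. Either $Y$ is a bridge or both attaching nodes are separating, so $\Sigma\ge4\min(\ell_{\nu_1},\ell_{\nu_2})$. For $p=1$ we have $n\le4$ by (c), because an automorphism of order $6$ has only one fixed point. Thus $\Sigma\ge1$. For $p=2$ we get $a'+\Sigma>2/5+4/6$ if all $n\le6$, and $a'+\Sigma>7/8+4/10$ otherwise.

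Finally let $k=3$ and $p=1$. If all $n=2$, then $a'+\Sigma>2/5+3/4$. Otherwise (c) forces $n=3$. Then $\Lambda\ge9/2$ by \eqref{eq:lef}, and $a'+\Sigma>1/2+1/2$.
\end{proof}

Lemmas \ref{lem:K} and \ref{lem:age} combine to give:

\begin{proposition}\label{prop:crit}
Suppose that $13\lambda-\delta+h$ is the sum of a big class and an effective divisor $E$ on $X$. Suppose also that for every $\Gamma$ there are admissible weights with
\[
\ord_\Gamma E\ge\sum_\nu w_\nu\ell_\nu+3\rho_\Gamma .
\]
Then $X$ is of general type.
\end{proposition}

\begin{proof}
The divisor $E+\sum(r_\Gamma-1)\Gamma$ is effective, so $K_X$ is big.
\end{proof}

\section{Constructing classes on the theta-null divisor}\label{sec:div}

In this section $Z=\mathcal T_g$. A general curve in $Z$ has exactly one vanishing theta-null $\eta$, and $V=H^0(C,\eta)=\langle s_0,s_1\rangle$ is a base point free pencil \cite{T87}. The conormal differential is the Wronskian $q=s_0\,ds_1-s_1\,ds_0$ \cite{N}. Its divisor is the ramification divisor of the pencil. We choose $X$ so that it also maps to Cornalba's space of even spin curves \cite{C}.

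\subsection{Boundary divisors}

A nonseparating node has \emph{type $\alpha$} if the Dehn twist in its vanishing cycle fixes $\eta$, and \emph{type $\beta$} otherwise. A separating node is \emph{odd} if $\eta$ is odd on both sides. The spin stack is smooth. At a node of type $\beta$ it has a coordinate $\tau_\nu$ with $\tau_\nu^2=t_\nu$.

Let $\alpha$, $\beta$ and $\delta^-$ be the divisors with local equations $\prod_\alpha t_\nu$, $\prod_\beta\tau_\nu$ and $\prod_{\rm odd}t_\nu$. Then $\delta_0=\alpha+2\beta$.

Let $\theta(z)$ be the theta function with characteristic $\eta$, and let $P$ be a reduced local equation of the closure of the spin theta-null divisor. By \cite{T88,Ts91} we have, up to a unit,
\begin{equation}\label{eq:theta}
\theta(0)=P^2\prod_\alpha t_\nu^{1/8}\prod_{\rm odd}t_\nu .
\end{equation}
So $\{P=0\}$ has class $\lambda/4-\alpha/16-\delta^-/2$. On $\Mb_g$ this is Teixidor's formula
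\begin{equation}\label{eq:class}
[\overline{\mathcal T}_g]=2^{g-3}\Big((2^g+1)\lambda-2^{g-3}\delta_0-\sum_{i\ge1}(2^i-1)(2^{g-i}-1)\delta_i\Big).
\end{equation}

\subsection{The Hessian divisor}

Let $H$ be the Hessian matrix of $\theta(z)$ at $z=0$. Its determinant on the theta-null divisor of $\mathcal A_g$ was studied by Grushevsky and Salvati Manni \cite{GSM}. On $\mathcal T_g$ the determinant vanishes identically, so we use its leading term.

Let $\omega_1,\dots,\omega_g$ be the normalized differentials, and write
\[
H(x,y)=\sum_{i,j} H_{ij}\,\omega_i(x)\omega_j(y).
\]
At a general point of $\mathcal T_g$, the Riemann--Kempf singularity theorem says that $H(x,y)$ is a nonzero multiple of
\begin{equation}\label{eq:kempf}
\big(s_0(x)s_1(y)-s_1(x)s_0(y)\big)^2 .
\end{equation}
Thus $H$ has rank $3$, and its kernel is the annihilator of $\operatorname{Sym}^2V\subset H^0(C,\omega_C)$.

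\begin{lemma}\label{lem:order}
The function $\det H$ vanishes to order exactly $g-3$ along $\{P=0\}$.
\end{lemma}

\begin{proof}
Take a transverse disc at a general point, with a coordinate $u$ such that $\theta(0)=u^2$. Write $H=H_0+uH_1+O(u^2)$. We must show that $H_1$ is nondegenerate on $\ker H_0$, which has dimension $g-3$.

Let $x_1,\dots,x_{g-1}$ be a reduced fibre of the pencil. Extend these points to sections over the disc, and fix local coordinates along them. By the heat equation and Rauch's variational formula, the quadratic differential $H(x,x)$ is a nonzero constant multiple of the differential of $\theta(0)$ on moduli. Hence
\[
H(x_i,x_i)=c\,u\,q(x_i)+O(u^2),\qquad c\,q(x_i)\ne0 .
\]

Let $E$ be the prime form and $B$ the fundamental bidifferential. Fay's identity \cite[Corollary 2.12]{Fay} reads
\[
H(x,y)+\theta(0)B(x,y)=\frac{\theta(x-y)^2}{\theta(0)\,E(x,y)^2}.
\]
Evaluate it at $(x_i,x_j)$ with $i\ne j$. The left side is holomorphic in $u$, and it vanishes at $u=0$ by \eqref{eq:kempf}. The right side is a square. Therefore $H(x_i,x_j)=O(u^2)$.

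Evaluation at the $x_i$ gives a map $\mathbb C^{g-1}\to H^0(C,\omega_C)^\vee$. The space $\operatorname{Sym}^2V$ restricts to a line on the fibre, so the preimage of $\ker H_0$ is a hyperplane. By the two estimates, $H_1$ pulls back on this hyperplane to the restriction of the diagonal form with entries $c\,q(x_i)$. A nondegenerate form on $\mathbb C^{g-1}$ has rank at least $g-3$ on any hyperplane. This proves the lemma.
\end{proof}

\begin{proposition}\label{prop:psi}
The following class is effective on $X$:
\[
\Psi=\frac{g+11}4\lambda-\frac{g+3}{16}\alpha-\beta-\frac{g-1}2\delta^- .
\]
\end{proposition}

\begin{proof}
Near any spin curve, choose $a$-cycles whose span contains the vanishing cycles. Let $\gamma_\nu\in\mathbb Z^g$ be the coordinates of the latter. The period matrix is $\sum\frac{\log t_\nu}{2\pi i}\gamma_\nu\gamma_\nu^T$ plus a matrix that is holomorphic on the deformation space.

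The term of the theta series with index $n$ therefore carries the factor $\prod t_\nu^{(n\cdot\gamma_\nu)^2/2}$. Here $n\cdot\gamma_\nu$ lies in $\frac12+\mathbb Z$ for type $\alpha$, and in $\mathbb Z$ for type $\beta$. So
\[
\widetilde H=H\Big/\prod_\alpha t_\nu^{1/8}
\]
is holomorphic on the chart of the spin stack.

At a node of type $\beta$, only the terms with $n\cdot\gamma_\nu=0$ survive on $\{\tau_\nu=0\}$. Thus $\widetilde H\gamma_\nu=0$ there. At an odd node, $\widetilde H$ is holomorphic in $t_\nu$. On $\{t_\nu=0\}$ the theta function is a product of two odd functions, so $\widetilde H$ has rank at most $2$. Together with Lemma \ref{lem:order}, this shows that
\[
\psi=\frac{\det\widetilde H}{P^{g-3}\,\prod_\beta\tau_\nu\,\prod_{\rm odd}t_\nu^{\,g-2}}
\]
is holomorphic and generically nonzero on $\{P=0\}$.

Under a change of symplectic basis, $H$ transforms as a symmetric tensor of weight $1/2$, up to a term divisible by $\theta(0)$. That term is $O(P^2)$ and changes $\det H$ by $O(P^{g-2})$. So a power of $\psi$ defines a global section on $\{P=0\}$. By \eqref{eq:theta}, the class of $\psi$ is
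\[
g\Big(\frac\lambda2-\frac\alpha8\Big)+2\lambda-(g-3)\Big(\frac\lambda4-\frac\alpha{16}-\frac{\delta^-}2\Big)-\beta-(g-2)\delta^-=\Psi .\qedhere
\]
\end{proof}

\subsection{The branch points}

The next result replaces Lemma \ref{lem:h}. It uses invariant theory in the manner of Cornalba and Harris \cite{CH}.

\begin{proposition}\label{prop:branch}
The following class is big on $X$:
\[
N_\theta=h+\frac\kappa{g-1}+\frac\lambda2-\frac\alpha8 .
\]
\end{proposition}

\begin{proof}
The branch divisor of the pencil is a binary form of degree $4g-4$. Its roots have multiplicity at most $g-2$, so it is stable. We obtain a rational map from $X$ to the GIT quotient of binary forms. It is generically finite by the Riemann existence theorem, and after blowing up $X$ we may assume that it is a morphism.

Let $L$ be the pullback of the polarization, normalized so that invariants of degree $d$ are sections of $dL$. Then $L$ is big. By \cite{BDPP}, it suffices to show $L\le(g-1)N_\theta$ on every curve $T$ meeting a suitable open set.

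After base change, $T$ carries a family of quasi-stable spin curves $\pi\colon S\to T$ with general fibre $F$. We have $\eta^2=\omega(-E)$, where $E$ is effective and supported on the exceptional components. Moreover $\omega\cdot E=0$ and $E^2=-(\delta-\alpha)$. Riemann--Roch gives
\[
\deg\det R\pi_*\eta=\lambda+\frac{E^2-\kappa}8=-\frac\lambda2+\frac\alpha8 .
\]

Put $\mathcal V=\pi_*\eta$ and $c=-\deg\mathcal V$. The direct image of $\eta$ on the stable model is self-dual with values in $\omega$. By relative duality, $R^1\pi_*\eta$ modulo torsion is $\mathcal V^\vee$. Hence
\begin{equation}\label{eq:c}
2c\le\lambda/2-\alpha/8 .
\end{equation}

Blow up $S$ so that the pencil defines a morphism $\varphi\colon S\to\mathbb P(\mathcal V)$, and keep the names of pulled back classes. If $\xi$ is the tautological class, then $\eta-\varphi^*\xi$ is vertical and effective. Let $R$ be the closure of the ramification divisor of the generic fibre.

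Since $(\xi+\frac c2F)^2=0$, an invariant of degree $d$ evaluated on the branch divisor $\varphi_*R$ is a section of a line bundle of degree $d\,\varphi_*R\cdot(\xi+\frac c2F)$. The divisor $R$ is horizontal, so it meets effective vertical divisors nonnegatively. Thus
\[
L\cdot T\le R\cdot\varphi^*\xi+(2g-2)c\le\tfrac12R\cdot\omega+(2g-2)c .
\]

Finally, $R$ is the horizontal part of the divisor of $q$, which has class $2\omega+hF$. As $\omega$ is nef on fibres, we get $R\cdot\omega\le2\kappa+(2g-2)h$. With \eqref{eq:c} this gives $L\cdot T\le(g-1)N_\theta\cdot T$.
\end{proof}

\section{Application to the birational geometry of divisors}\label{sec:app}

\subsection{The theta-null divisor}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We first check that $\mathcal T_g$ is not a component of $D$. A Brill--Noether divisor is irreducible and its slope differs from that of \eqref{eq:class}. For the Petri divisor, the coefficient of $\lambda$ is $2s\binom{g-2}{g/2-1}<14\cdot2^{g-2}$. This is smaller than the coefficient in \eqref{eq:class}, and an effective divisor cannot have a negative coefficient of $\lambda$. So $\mu=0$ in Lemma \ref{lem:D}.

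Set
\[
A=\frac6{g-5},\qquad B=\frac32-\frac1{g-1}-\frac3{g-5}\ \ge\ \frac{85}{78}.
\]
Comparing coefficients gives
\[
13\lambda-\delta+h\equiv(N_\theta+A\Psi+\varepsilon\lambda)+E ,
\]
where
\begin{align*}
E&=BG+\alpha+\beta+\sum_{i\ge1}\Big(Bb_i-1+\frac1{g-1}\Big)\delta_i+\frac{3(g-1)}{g-5}\,\delta^-,\\
\varepsilon&=11-\frac{3s}2-\frac{12-s}{g-1}-\frac{3(8-s)}{g-5}.
\end{align*}
The number $\varepsilon$ increases with $g$, decreases with $s$, and vanishes at $(g,s)=(14,34/5)$. So $\varepsilon\ge0$ by \eqref{eq:slope}. By Propositions \ref{prop:psi} and \ref{prop:branch}, the class in brackets is big.

The term $BG$ contributes at least $3\rho_\Gamma$ to $\ord_\Gamma E$. The remaining terms of $E$ define weights, and we check that they are admissible.

The weight is $1$ for type $\alpha$ and $1/2$ for type $\beta$. By \eqref{eq:slope}, it exceeds $6$ at separating nodes of type $i\ge2$. It exceeds $4$ for $i=1$, and it exceeds $7$ if that node is odd.

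The monodromy around $\Gamma$ preserves $\eta$, since $\eta$ is the only vanishing theta-null of the general curve. An automorphism of order $3$ or $6$ of an elliptic tail fixes only its odd theta characteristic. This gives the second condition.

If $\sigma=1$, the third condition could fail only for a single node of type $\beta$ with $\ell_\nu=1$. The monodromy would then be the Dehn twist at that node, which does not preserve $\eta$. So the weights are admissible, and Proposition \ref{prop:crit} applies.
\end{proof}

\subsection{Arbitrary divisors}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first show that $\mu\le1$ and
\begin{equation}\label{eq:num}
(2g-3)(12-s)>11(g-1+\mu).
\end{equation}

Let $g+1$ be composite. If $\mu\ne0$, then $\overline Z$ is the support of $D$, and $1/\mu$ is its coefficient of $-\delta_0$. The class of $\overline Z$ is integral of slope $6+\frac{12}{g+1}$, so $\mu\le\gcd(12,g+1)/(g+1)$. Now \eqref{eq:num} follows from
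\[
11\gcd(12,g+1)<(g-1)(g-29),
\]
which holds for all $g\ge31$.

Let $g+1$ be prime, so that $g\ge46$. Pencils of cubic tails cover $\Delta_1$, and they have intersection zero with $D$ because $b_1=12-s$. Hence every component of $D$, of class $a\lambda-\sum c_i\delta_i$, satisfies $12c_0=a+c_1$. Here $a>0$, and moving the point of attachment of an elliptic tail shows $c_1\ge0$. So every $c_0$ is a positive integer, and $\mu\le1$. Now \eqref{eq:num} follows from
\[
g-18\ge28>\frac{(2g-3)(14g+4)}{g(g+2)} .
\]

Put $B=(2g-3)/(g-1+\mu)$, so that $1.9<B<2$. By Lemma \ref{lem:D},
\[
13\lambda-\delta+h\equiv\big((1+B\mu)N+(B(12-s)-11)\lambda\big)+E ,
\]
where
\[
E=BG+\delta_0+\sum_{i\ge1}\big(B(b_i-1)+1\big)\delta_i .
\]
The class in brackets is big by Lemma \ref{lem:h} and \eqref{eq:num}. The term $BG$ contributes at least $3\rho_\Gamma$. The weights are $1$ at nonseparating nodes and exceed $6$ at separating nodes, so they are admissible. Proposition \ref{prop:crit} completes the proof.
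\end{proof}

\begin{thebibliography}{BDPP}
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).
\bibitem[C]{C} M. Cornalba, Moduli of curves and theta-characteristics, in: Lectures on Riemann surfaces, World Scientific, 1989.
\bibitem[CH]{CH} M. Cornalba, J. Harris, Divisor classes associated to families of stable varieties, with applications to the moduli space of curves, Ann. Sci. \'ENS 21 (1988).
\bibitem[EH87]{EH87} D. Eisenbud, J. Harris, The Kodaira dimension of the moduli space of curves of genus $\ge23$, Invent. Math. 90 (1987).
\bibitem[EH89]{EH89} D. Eisenbud, J. Harris, Irreducibility of some families of linear series with Brill--Noether number $-1$, Ann. Sci. \'ENS 22 (1989).
\bibitem[F10]{F10} G. Farkas, The birational type of the moduli space of even spin curves, Adv. Math. 223 (2010).
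\bibitem[F26]{F26} G. Farkas, Non-abelian Brill--Noether divisors and the Kodaira dimension of $\Mb_{19}$ and $\Mb_{20}$, arXiv:2612.45211.
\bibitem[FV09]{FV09} G. Farkas, A. Verra, The intermediate type of certain moduli spaces of curves, preprint, 2009.
\bibitem[FV26]{FV26} G. Farkas, A. Verra, The moduli space of curves of genus 16 is uniruled, arXiv:2610.12364.
\bibitem[Fay]{Fay} J. Fay, Theta functions on Riemann surfaces, Lecture Notes in Math. 352, Springer, 1973.
\bibitem[Fr]{Fr} E. Freitag, Holomorphic tensors on subvarieties of the Siegel modular variety, in: Automorphic forms of several variables, Birkh\"auser, 1984.
\bibitem[GSM]{GSM} S. Grushevsky, R. Salvati Manni, Jacobians with a vanishing theta-null in genus 4, Israel J. Math. 164 (2008).
\bibitem[HM]{HM} J. Harris, D. Mumford, On the Kodaira dimension of the moduli space of curves, Invent. Math. 67 (1982).
\bibitem[N]{N} D. S. Nagaraj, On the moduli of curves with theta-characteristics, Compositio Math. 75 (1990).
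\bibitem[T87]{T87} M. Teixidor i Bigas, Half-canonical series on algebraic curves, Trans. Amer. Math. Soc. 302 (1987).
\bibitem[T88]{T88} M. Teixidor i Bigas, The divisor of curves with a vanishing theta-null, Compositio Math. 66 (1988).
\bibitem[Ts86]{Ts86} S. Tsuyumine, Multi-tensors of differential forms on the Siegel modular variety and on its subvarieties, Tsukuba J. Math. 11 (1987).
\bibitem[Ts91]{Ts91} S. Tsuyumine, Thetanullwerte on a moduli space of curves and hyperelliptic loci, Math. Z. 207 (1991).
\bibitem[W]{W} R. Weissauer, Untervariet\"aten der Siegelschen Modulmannigfaltigkeiten von allgemeinem Typ, Math. Ann. 275 (1986).
\end{thebibliography}

\end{document}
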